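# SIMPLE JORDAN SUPERALGEBRAS AND LIE SUPERALGEBRAS GRADED BY THE ROOT SYSTEM A₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple Jordan superalgebras of characteristic zero, with no restriction on the dimension and without assuming an identity element in the superalgebra or in its even part. Up to twisting and extension of scalars, the list is the one conjectured by Cantarini and Kac. This determines the simple Lie superalgebras on which $\mathfrak{sl}_2$ acts as a sum of adjoint and trivial modules.

2020 *Mathematics Subject Classification.* Primary 17C70; Secondary 17B70.

## §1. Introduction

The recognition theorems of Berman and Moody [BM] and of Benkart and Zelmanov [BZ] reduce the study of a Lie algebra graded by a finite root system to that of a coordinate algebra. Benkart and Elduque extended this theory to superalgebras. For the root system $\mathrm A(m,n)$, $m\ne n$, they showed that the coordinates form an associative superalgebra [BE].

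In rank one the coordinates are Jordan. By a theorem of Tits [T], a Lie superalgebra on which $\mathfrak{sl}_2$ acts by derivations as a sum of adjoint and trivial modules has the form

$$L=(\mathfrak{sl}_2\otimes J)\oplus D,\qquad [a\otimes u,b\otimes v]=[a,b]\otimes uv+\kappa(a,b)\langle u\mid v\rangle. \tag{1.1}$$

Here $J$ is a Jordan superalgebra, $\kappa$ is a fixed multiple of the Killing form, and $\langle u\mid v\rangle$ acts on $J$ as the commutator of the multiplications by $u$ and $v$. The $\mathrm A_1$-graded Lie superalgebras arise from unital $J$. To know the simple Lie superalgebras of the form (1.1) is to know the simple Jordan superalgebras.

Simple Jordan *algebras* of arbitrary dimension were classified by Zelmanov [Z]. For superalgebras, the finite-dimensional case in characteristic zero is due to Kac [K] and Kantor [Ka], and the graded case of growth one to Kac, Martínez and Zelmanov [KMZ]. Cantarini and Kac [CK] settled the linearly compact case and proposed a list in general; see [CK, Appendix A] and [SZ1, Conjecture 1.1]. Shestakov and Zelmanov confirmed it for unital superalgebras whose even part is finite-dimensional or of Clifford type [SZ1]. Their preprint [SZ2] takes up the general unital case. It is the closest earlier work, and for unital superalgebras our results overlap with it, although we do not use it. All of these results on superalgebras assume an identity element or a finiteness condition. We assume neither.

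The list involves two particular superalgebras over $\Gamma=\mathbb F[[t]]$, where $\mathbb F$ is algebraically closed. The Cheng–Kac superalgebra $JCK$ has even elements $(f,\mathbf a)$ and odd elements $[g,\mathbf b]$, with $f,g\in\Gamma$ and $\mathbf a,\mathbf b\in\Gamma^3$, and

$$\begin{aligned}
(f,\mathbf a)(f_1,\mathbf a_1)&=(ff_1+\mathbf a\cdot\mathbf a_1,\ f\mathbf a_1+f_1\mathbf a),\\
[g,\mathbf b](f,\mathbf a)&=[gf,\ f\mathbf b+g\mathbf a'+\sqrt{-1}\,\mathbf b\times\mathbf a],\\
[g,\mathbf b][g_1,\mathbf b_1]&=(g'g_1-gg_1',\ g_1\mathbf b-g\mathbf b_1).
\end{aligned}\tag{1.2}$$

The nonunital superalgebra $JS=\Gamma\oplus\Gamma y$ has even part $\Gamma$, with $f(gy)=\frac12fgy$ and $(gy)(hy)=gh'-g'h$.

**Definition 1.3.** *A Jordan superalgebra $J$ is*

(i) **hermitian** *if it is the superalgebra $H(R,*)$ of symmetric elements of a $*$-simple associative superalgebra $R$ with superinvolution (this includes $R^{+}$ for simple $R$);*

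(ii) *the* **superalgebra of a superform** *if $J=\mathbb F1\oplus V$, with product on $V$ given by a nondegenerate even supersymmetric form;*

(iii) *a* **twisted Kantor double** *if $J=\Gamma\oplus\mathcal L$, where $\Gamma$ is a unital associative subalgebra, the product makes $\mathcal L$ a projective $\Gamma$-module of rank $(0|1)$, and $\mathcal L\mathcal L\subseteq\Gamma$;*

(iv) *a* **twisted form** *of $JCK$ or $JS$ if it is a subalgebra of that superalgebra, $Z=J\cap\mathbb F[[t]]$ is unital and differentiably simple, $J$ is a finitely generated projective $Z$-module, and $J\otimes_Z\mathbb F[[t]]$ maps bijectively onto that superalgebra.*

When $\mathcal L=\Gamma x$ is free, (iii) is the Kantor double of a Jordan bracket [Ka], [KM], with $(ax)(bx)=\pm\{a,b\}$. Modules that are not free do occur [Zh].

Our main result (Theorem 7.1) says that a simple Jordan superalgebra is hermitian, or else becomes finite-dimensional or of one of the types (ii)–(iv) after an extension of scalars. In particular, it is hermitian whenever its even part has no identity element (Corollary 7.2). The proof has four steps.

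**Procedure 1.4.**

1. If the even part satisfies no polynomial identity, show that the superalgebra is hermitian (§2).
2. Use the Lie superalgebra (1.1) to show that the odd part has an irreducible quotient over the even part, after extending scalars (§3). This step replaces the missing identity element and excludes nil even parts.
3. If the quotient has dimension greater than one, show that the even part is semisimple (§4).
4. If it has dimension one, realize the superalgebra by functions on a formal supermanifold and read off its structure (§§5, 6).

Throughout, $\mathbb F$ has characteristic zero and $J=A\oplus M$ is a simple Jordan superalgebra with centroid $\mathbb F$, even part $A$ and odd part $M$. Every scalar extension of $J$ is then simple. Put $J^\sharp=J$ if $J$ is unital and $J^\sharp=\mathbb F1\oplus J$ otherwise, and let $A^\sharp$ be its even part. Every nonzero ideal of $J^\sharp$ contains $J$.

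We write $L_u$ for multiplication by $u$, and $\mathfrak d=\mathfrak d_{\bar0}\oplus\mathfrak d_{\bar1}$ for the span of the derivations $D_{u,v}=[L_u,L_v]$. Unless parities are specified, formulas refer to the Grassmann envelope, so that signs are implicit. We use the identities

$$L_{(uw)v}+L_uL_vL_w+L_wL_vL_u=L_{uv}L_w+L_{vw}L_u+L_{wu}L_v=L_wL_{uv}+L_uL_{vw}+L_vL_{wu},\tag{1.5}$$

$$D_{uv,w}+D_{vw,u}+D_{wu,v}=0.\tag{1.6}$$

An even idempotent $e$ has Peirce spaces $J_{11},J_{12},J_{22}$, on which $L_e$ is $1,\frac12,0$. The subspace $J_{12}+J_{22}+J_{12}^2$ is an ideal, and $k\mapsto2L_k$ is a homomorphism $J_{11}\to\mathrm{End}(J_{12})^+$. For $k\in J_{11}$ and $y,y'\in J_{12}$,

$$k(yy')=\big((ky)y'+(ky')y\big)_{11},\qquad \big((ky)y'\big)_{22}=\big(y(ky')\big)_{22}.\tag{1.7}$$

These facts are in [J]. A *submodule* of $M$ is a subspace stable under $L_A$. The *annihilator* of a quotient $U$ of $M$ is the set of $b\in A^\sharp$ such that $L_{bc}=0$ on $U$ for all $c\in A^\sharp$. It is an ideal by (1.5).

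## §2. Superalgebras whose even part is not PI

An *s-identity* is a Jordan polynomial that vanishes on all special Jordan algebras. A Jordan algebra is *PI* if it satisfies an identity that is not an s-identity. Scalar extension does not affect this property.

**Lemma 2.1.** *Let $\mathbb F$ be algebraically closed. For finitely many multilinear s-identities $f_i$, there is a polynomial $g$ in other variables, not an s-identity, such that $f_ig=0$ in every Jordan algebra.*

*Proof.* Let the $f_i$ have variables among $x_1,\dots,x_k$, and put $r=2k$. We work in the free unital Jordan algebra on $t$, the $x_i$ and $y_1,\dots,y_r$. For a nonempty set $\Sigma$ of variables other than $t$, let $P_\Sigma$ be the span of the monomials in $t$ and $\Sigma$ that are linear in each member of $\Sigma$.

The unital multiplication envelope of $\mathbb F[t]$ is $C=\mathbb F[s_1,s_2]^{S_2}$, with $L_{t^n}=\frac12(s_1^n+s_2^n)$. The substitutions $z\mapsto cz$ make $P_\Sigma$ a module over $C_\Sigma=\bigotimes_{z\in\Sigma}C$. A maximal ideal $\mathfrak m$ of $C_\Sigma$ assigns to each $z$ a maximal ideal $\mathfrak m_z$ of $C$, that is, an unordered pair of scalars.

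The module $P_\Sigma$ is finitely generated. This is clear for $|\Sigma|=1$. By Macdonald's theorem, $P_{\{z,w\}}$ embeds in the span of the associative words $t^izt^jwt^l$ and $t^iwt^jzt^l$. This span consists of two copies of a polynomial ring in three variables, each finite over $C\otimes C$. For larger $\Sigma$, the space $P_\Sigma$ is spanned by the generators of $P_{\{z,w\}}$ evaluated on $P_{\Sigma'}\times P_{\Sigma''}$, where $\Sigma=\Sigma'\sqcup\Sigma''$, and induction applies.

Let $f$ be one of the $f_i$, let $Y=(\cdots(y_1y_2)\cdots)y_r$, and let $\Sigma$ be the set of variables of $fY$. Suppose that $\mathfrak m$ assigns more than $2k$ different scalars to the $y_j$. We claim that $fY\in\mathfrak m^nP_\Sigma$ for every $n$.

Set the variables outside $\Sigma\cup\{t\}$ to zero. Factor out the ideal generated by all $\mathfrak m_z^nz$ and all monomials of degree at least two in some $z\in\Sigma$. The quotient is $\mathbb F[t]\oplus\mathfrak N$ with $\mathfrak N$ finite-dimensional, and its multilinear part is $P_\Sigma/\sum_z\mathfrak m_z^nP_\Sigma$. A nonzero ideal of $\mathbb F[t]$ annihilates $\mathfrak N$, and we factor it out as well. Now $t$ is algebraic, with spectral idempotents $e_\lambda$, and each variable lies in the Peirce space named by its pair.

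Let $e$ be the sum of the $e_\lambda$ with $\lambda$ assigned to some $x_i$. The $x_i$ lie in the Peirce 1-space of $e$. As $f$ is an s-identity, it annihilates the Peirce $\frac12$-space. By (1.7) it annihilates the whole ideal generated by $1-e$. That ideal contains some $y_j$, so $fY=0$ in the quotient. This proves the claim.

By Krull's intersection theorem, $C_\Sigma\cdot fY$ is supported on the closed set where the $y_j$ receive at most $2k$ scalars. Take distinct $\lambda_0,\dots,\lambda_r$. Choose $c$, in the factors of $C_\Sigma$ belonging to the $y_j$, that vanishes on this closed set but not at the point $y_j\mapsto\{\lambda_{j-1},\lambda_j\}$. For large $n$, the polynomial $g=c^nY$ satisfies $f_ig=0$ for all $i$. It is nonzero on the symmetric matrices $t=\mathrm{diag}(\lambda_0,\dots,\lambda_r)$, $y_j=E_{j-1,j}+E_{j,j-1}$. $\square$

We also need Zelmanov's tetrad-eating ideal [Z], [McZ]: the free special Jordan algebra has a nonzero T-ideal $\mathcal H$ that contains the $n$-tad $h_1\cdots h_n+h_n\cdots h_1$ for all $h_i\in\mathcal H$.

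**Theorem 2.2.** *If $A$ is not PI, then $J$ is hermitian.*

*Proof.* Suppose that a multilinear s-identity has nonzero values on $J$, and let $W$ be their span. Since $W$ is stable under derivations, $L_uL_vL_w-L_wL_vL_u$ maps $W$ into $JW$. By (1.5), $W+JW+J(JW)$ is an ideal. So $J$ is spanned by the values of three s-identities. After extending scalars, the values of the polynomial $g$ of Lemma 2.1 annihilate $J$. Hence they vanish, and $A$ is PI, a contradiction.

Thus there is an epimorphism $\pi:S\to J$ from a free special Jordan superalgebra, with kernel $\mathcal K$. Since $A$ is not PI, $\mathcal H(J)=J$. Let $R$ be the associative superalgebra generated by $\mathcal H(S)$, with the reversal superinvolution. Then $H(R,*)=\mathcal H(S)$.

Let $\mathcal K'\subseteq\mathcal K$ be spanned by the values of multilinear elements of $\mathcal H$ with at least one argument in $\mathcal K$. It contains $\mathcal K\circ\mathcal H(S)$, and also every $n$-tad on $\mathcal H(S)$ with an entry in $\mathcal K'$. So $\mathcal K'$ is the symmetric part of the ideal that it generates in $R$. After factoring out that ideal, we have an epimorphism $\pi:H=H(R,*)\to J$ whose kernel $\bar{\mathcal K}$ satisfies $\bar{\mathcal K}\circ H=0$.

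An element $k\in\bar{\mathcal K}$ anticommutes with both $h$ and $h^2$ for $h\in H$, so $kh^2=h^2k=0$. Since $H=H\circ H+\bar{\mathcal K}$, the subalgebra generated by $\bar{\mathcal K}$ is an ideal of $R$ annihilating $H\circ H$. The image of its symmetric part annihilates $J$, so that symmetric part is $\bar{\mathcal K}$. Factoring again, we get $J=H(R,*)$ with $R$ generated by $J$. The quotient of $R$ by its largest $*$-ideal with zero symmetric part is $*$-simple. $\square$

## §3. The $A$-module structure of the odd part

From now on $M\neq0$. By simplicity, $M=AM$, and $MM$ generates $A$ as an ideal. For a submodule $M'$, the formula $D_{m,z}m'=m(zm')+z(mm')$ shows that

$$(M'M')M\subseteq M'\iff D_{M',M}M'\subseteq M'.\tag{3.1}$$

The next lemma is the substitute for an identity element. Its proof uses a Weisfeiler filtration [W], in the manner of the classical argument that a perfect subideal is an ideal.

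**Lemma 3.2.** *There is a finite set $X\subseteq M$ such that $M$ is the only submodule that contains $X$ and satisfies (3.1).*

*Proof.* Form $\mathfrak L=(\mathfrak{sl}_2\otimes J^\sharp)\oplus\mathfrak d$ as in (1.1). Then $\mathfrak L'=(\mathfrak{sl}_2\otimes J)\oplus\mathfrak d$ is a perfect minimal ideal. For a submodule $M'$, let

$$\mathfrak b(M')=\mathfrak{sl}_2\otimes(A^\sharp+M')+D_{A+M',A+M'}.$$

This is a subalgebra. Let $\mathfrak m(M')$ be its odd part.

Fix a nonzero $y\in\mathfrak{sl}_2\otimes M$. It generates $\mathfrak L'$ as an ideal, and it lies in $[\mathfrak L',\mathfrak L']$. Expressing this involves only finitely many elements. So there is a submodule $M_X$, generated by a finite set $X$, such that $y\in\mathfrak m(M_X)$ and the ideal $\mathfrak h$ of $\mathfrak b(M_X)$ generated by $y$ satisfies $y\in[\mathfrak h,\mathfrak h]$. Thus $\mathfrak h=[\mathfrak h,\mathfrak h]$. Moreover, $\mathfrak h$ lies in the subalgebra generated by $\mathfrak m(M_X)$, since that subalgebra is an ideal of $\mathfrak b(M_X)$.

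Let $M'\supseteq X$ satisfy (3.1). Define

$$\mathfrak p_0=\mathfrak{sl}_2\otimes(A^\sharp+M')+\{d\in\mathfrak d\mid d(A+M')\subseteq A+M'\},\qquad \mathfrak p_{-1}=\mathfrak p_0+\mathfrak L_{\bar1},$$

and $\mathfrak p_{k+1}=\{l\in\mathfrak p_k\mid[l,\mathfrak p_{-1}]\subseteq\mathfrak p_k\}$ for $k\ge0$. Then $\mathfrak p_0$ is a subalgebra, and

$$[(\mathfrak p_0)_{\bar1},\mathfrak L_{\bar1}]\subseteq\mathfrak{sl}_2\otimes A+D_{M',M}+D_{A,A}\subseteq\mathfrak p_0.$$

Hence $[\mathfrak p_0,\mathfrak p_{-1}]\subseteq\mathfrak p_{-1}$ and $(\mathfrak p_0)_{\bar1}\subseteq\mathfrak p_1$. Induction gives $[\mathfrak p_i,\mathfrak p_j]\subseteq\mathfrak p_{i+j}$ for $i,j\ge0$.

Now $\mathfrak h\subseteq\mathfrak p_1$ is perfect, so $\mathfrak h\subseteq\bigcap_k\mathfrak p_k$. This intersection is an ideal, because $\mathfrak p_{-1}$ generates $\mathfrak L$. It therefore contains $\mathfrak L'$, and $M'=M$. $\square$

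Let $M'$ be any submodule, and let $m,m'\in M'$ and $a\in A$. Since $L_mA\subseteq M'$, identity (1.5) gives the following relations on $M/M'$:

$$L_{mm'}L_a=L_aL_{mm'}=L_{(mm')a}=L_{(am)m'}.\tag{3.3}$$

In particular $L_{mm'}L_a$ commutes with $L_A$, so $L_{mm'}[L_a,L_b]=0$ on $M/M'$ for all $a,b\in A$.

**Definition 3.4.** *A* **point** *of $J$ over a field $\mathbb K\supseteq\mathbb F$ is a pair of $\mathbb F$-linear maps $\tau:A\to\mathbb K$ and $\varphi:M\to\mathbb K$, with $\varphi\ne0$, such that $\varphi(am)=\tau(a)\varphi(m)$.*

**Proposition 3.5.** *Let $M_0$ be a proper submodule stable under $\mathfrak d_{\bar0}$. Then one of the following holds.*

(a) *$M/M_0$ is finitely generated and has an irreducible quotient on which the operators $L_a$, $a\in A$, do not all commute.*

(b) *$J$ has a point, over some extension field, with $\varphi(M_0)=0$.*

*Proof.* Let $Q=M/M_0$, and let $Q^c$ be the submodule generated by all $[L_a,L_b]Q$. Suppose that $Q^c=Q$, and put $M'=M_0+M_X$. By (3.3), $L_{M'M'}$ vanishes on $M/M'$. So $M'=M$ by Lemma 3.2, and (a) follows.

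Suppose that $Q^c\ne Q$. By Lemma 3.2, $X$ generates $M$ under $L_A$ and $\mathfrak d_{\bar0}$. So $Q/Q^c$ has a quotient $W$ that is irreducible under the unital algebra $\mathcal A$ generated by these operators. Let $C$ be the commutative algebra generated by $L_A$ on $W$, with no identity adjoined. It is stable under $\mathfrak d_{\bar0}$, and $CW=W$.

We claim that some $L_a$ is not locally nilpotent on $W$. The argument is modelled on Posner's [P]. For $0\ne w\in W$ we have $\mathcal ACw=W$. So $w=Tw$ for a finite sum $T=\sum h_ic_i$, where $c_i\in C$ and the $h_i$ are words of length at most $k$ in a finite subset of $\mathfrak d_{\bar0}$. Move the derivations in $T^n$ to the left. Each term then ends in a product of $n$ derivatives of the $c_i$, of total order at most $kn$. At least half of these factors have order at most $2k$, and so belong to a fixed finite subset of $C$. If all $L_a$ were locally nilpotent, we would get $T^nw=0$ for large $n$. This proves the claim.

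Fix such an $a$, and $m\in M$ whose image in $W$ is killed by no power of $L_a$. Choose a finite set $S\subseteq M$, containing $m$, such that $a$ lies in the ideal generated by $SS$. Let $M_\alpha\supseteq S$ be a finitely generated submodule. Its image in $W$ is a finitely generated module over $\mathbb F+C$, and its support contains a prime not containing $L_a$. The fibre at this prime gives a point of the subalgebra $A\oplus M_\alpha$ with $\tau(a)\ne0$ and $\varphi(M_\alpha\cap M_0)=0$.

We can also arrange that $\varphi(S)\ne0$. Suppose that $\varphi(S)=0$. If $\tau(SS)=0$, then (3.3), applied to $\ker\varphi$ after extending scalars, puts $SS$ in the annihilator of the one-dimensional quotient. This contradicts $\tau(a)\ne0$. So $\tau(yx)\ne0$ for some $x,y\in S$. Choose $z\in M_\alpha$ with $\varphi(z)\ne0$. Then $\varphi(D_{y,z}x)=\tau(yx)\varphi(z)\ne0$. Composing with $\exp(tD_{y,z})$ gives a point over a field of Laurent series that is nonzero on $x$ and still zero on $M_\alpha\cap M_0$.

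Finally, take the ultraproduct of these points, using an ultrafilter that contains all the sets $\{\beta\mid M_\beta\supseteq M_\alpha\}$. The result is a point of $J$, which is nonzero because $S$ is finite. $\square$

## §4. Irreducible quotients of dimension greater than one

In this section $A$ is PI, and $\mathbb F$ is algebraically closed and uncountable, with $|\mathbb F|>\dim J$. Let $U=M/M'$ be an irreducible quotient on which the $L_a$ do not all commute. By Schur's lemma, $\mathrm{End}_AU=\mathbb F$. Let $I$ be the annihilator of $U$, and put $\bar A=A^\sharp/I$. We use three known results.

- The universal multiplicative envelope of a finitely generated PI Jordan algebra is PI [Me].
- Every nonzero ideal of a nondegenerate PI Jordan algebra meets the center [FGM, §3].
- A simple PI Jordan algebra is finite-dimensional over its center or is the algebra of a bilinear form [Z].

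**Lemma 4.1.** *The algebra $\bar A$ is a direct sum of at most two simple algebras with center $\mathbb F$. Its center acts on $U$ by scalars, and the identity of each summand acts by a nonzero scalar.*

*Proof.* Let $p$ lie in a nil ideal of $\bar A$, and suppose that $L_pu\ne0$. Then $u=TL_pu$, where $L_p$ and $T$ belong to the multiplication algebra on $U$ of a finitely generated subalgebra. That algebra is finitely generated and PI, so its irreducible modules are finite-dimensional. A nil ideal annihilates every finite-dimensional irreducible bimodule [J, Ch. VI]. Thus $L_p$ lies in the Jacobson radical, and $u=0$, a contradiction. So $\bar A$ has no nonzero nil ideals, and it is nondegenerate.

Let $z$ be central and $a\in\bar A$. The derivation $D_{z^n,a}$ vanishes on $\bar A$, so it acts on $U$ as a scalar $c_n$. From $L_{z^3}=3L_{z^2}L_z-2L_z^3$ we get

$$c_3=3c_2L_z+3c_1L_{z^2}-6c_1L_z^2.$$

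Taking the commutator with $L_a$ gives $6c_1c_2=12c_1^2L_z$. If $c_1\ne0$, then $L_z$ is a scalar, which forces $c_1=0$. So $c_1=0$ for all $a$, and $L_z$ is a scalar.

If $L_z=0$, then $L_{z^2a}=L_{z^2}L_a$ by (1.5), so $z^2\in\mathbb F1$. Hence every central element satisfies a quadratic equation, and the center is $\mathbb F$ or $\mathbb F\oplus\mathbb F$. Since every nonzero ideal meets the center, the corresponding summands are simple. A summand whose identity acted as zero would annihilate $U$. $\square$

**Lemma 4.2.** *A derivation $d$ of $\bar A$ with $L_{d\bar A}=0$ on $U$ is zero.*

*Proof.* Suppose that $d$ is nonzero on a summand $A_1$. The traceless $b\in A_1$ with $L_b=0$ form a subspace that contains $dA_1$ and is stable under inner derivations. Inner derivations act irreducibly on the traceless part of $A_1$, unless $A_1$ is the algebra of a form on a plane. In that case $dA_1$ is already the whole traceless part. So $A_1$ acts by scalars.

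If $\bar A=A_1$, this contradicts the choice of $U$. If there are two summands, then $b\mapsto2L_b$ embeds $A_1$ in $\mathrm{End}(U)^+$. Then $A_1=\mathbb F$, and $d$ vanishes on $A_1$. $\square$

**Proposition 4.3.** *We have $I\cap A=0$. Hence $A$ is a direct sum of at most two unital simple algebras with center $\mathbb F$.*

*Proof.* Put $I_A=I\cap A$. By (3.3), $L_{mm'}$ is a scalar for $m,m'\in M'$, and this scalar kills all $[L_a,L_b]$. So it is zero, and $M'M'\subseteq I$. By (3.1), $D_{M',M}$ preserves $M'$, and hence it preserves $I$. It follows that for $a\in I_A$ the formula

$$\psi_a(u,v)=v(ua)+I$$

defines a bilinear map $U\times U\to\bar A$. Let

$$s_a(u,v)=\psi_a(u,v)+\psi_a(v,u)=D_{u,v}a+I,\qquad z_a(u,v)=\psi_a(u,v)-\psi_a(v,u).$$

Applying (1.5) with three odd elements to $a$ gives $u\,\psi_a(w,v)=w\,\psi_a(u,v)$ in $U$. Therefore

$$w\,z_a(u,v)=u\,s_a(v,w)-v\,s_a(u,w).\tag{4.4}$$

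Since $D_{u,v}$ is a derivation, $a\mapsto s_a(u,v)$ is a homomorphism of $A$-bimodules. By (1.6),

$$s_a(bu,v)=s_a(u,bv)\qquad(b\in A).\tag{4.5}$$

We show that $s=0$. If not, the common radical of the maps $s_a$ is a proper submodule of $U$ by (4.5), so it is zero. Since $\dim U>1$, there is then a finite-dimensional $Y\subseteq U$ on which their common radical has codimension at least two.

Call $a$ *admissible* if $s_a(Y,Y)$ is central. Any subbimodule of $\bar A^n$ is generated by its elements with central coordinates. So the admissible $a$ already give the same common radical on $Y$. By Lemma 4.1, they yield a linear space of scalar symmetric forms $(u,v)=L_{s_a(u,v)}$ on $Y$, again with that common radical. For such a form, (4.4) and (4.5) show that

$$(v,w)(u,w')-(u,w)(v,w')$$

is symmetric in $w,w'$. It is also antisymmetric, so it vanishes. Thus all these forms have rank at most one. They are then proportional, and their common radical has codimension at most one. This contradiction proves that $s=0$.

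By (4.4), all values of $\psi$ now act as zero on $U$. Applying (1.5) with arguments $b,v,u$ to $a$ shows that they span an ideal of $\bar A$. So $\psi=0$. In other words, $I_AM$ lies in

$$M''=\{m\in M'\mid Mm\subseteq I\}.$$

For $m\in M''$ and $v\in M$, the derivation $D_{m,v}$ maps $M$ into $M'$. It therefore induces a derivation of $\bar A$ to which Lemma 4.2 applies. Hence $v(mb)=D_{m,v}b-m(vb)\in I$ for $b\in A$, and $M''$ is a submodule. Now $I_A+M''$ is a proper ideal of $J$, so $I_A=0$. $\square$

**Proposition 4.6.** *The algebra $A$ is finite-dimensional. If $M$ is finitely generated, then $J$ is finite-dimensional.*

*Proof.* The second statement follows from the first, since a finite-dimensional Jordan algebra has a finite-dimensional multiplicative envelope. Suppose that $A$ has a summand $A_1=\mathbb F\epsilon\oplus V$, the algebra of a form on an infinite-dimensional space.

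*Case 1: $\epsilon$ is not an identity for $J$.* Take Peirce spaces relative to $\epsilon$. Then $J_{12}\subseteq M$ is a nonzero module for the Clifford algebra of $V$, and $(J_{12}^2)_{11}=J_{11}$ by simplicity.

Choose orthogonal hyperbolic pairs $p_i,q_i\in V$, $1\le i\le9$, and take weights relative to the derivations $D_{p_i,q_i}$. The weights of $A$ are $0$ and $\pm\varepsilon_i$, nineteen in all. The weights of $J_{12}$ are all the vectors $(\pm\frac12,\dots,\pm\frac12)$. There are weight vectors $x,y\in J_{12}$ with $xy=p_2$. By (1.6),

$$D_{p_1,p_2}=\pm D_{p_1x,y}\pm D_{x,p_1y}.$$

The right side kills every weight vector of $J_{12}$ whose products with $x,y,p_1x,p_1y$ vanish. So it is nonzero on at most $4\cdot19=76$ weight spaces. The left side is nonzero on $2^7=128$ of them, a contradiction.

*Case 2: $\epsilon=1$.* This case also follows from [SZ1, Theorem 2]; we give a short proof. Take $v\in V$ with $v^2=1$, and use Peirce spaces relative to $\frac12(1+v)$. Put $V'=v^\perp$. The Lie algebra $\mathfrak s=D_{V',V'}$ is the finitary orthogonal algebra of $V'$, so it is simple. For $w\in V'$ with $w^2=1$, the automorphism $\theta=2L_w^2-1$ normalizes $\mathfrak s$ and interchanges $J_{11}$ and $J_{22}$.

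Let $d=D_{m,m'}$ with $m,m'\in M_{11}$. It kills $v$ and $J_{22}$. So $[d,\mathfrak s]\subseteq\mathfrak s$ kills $J_{22}$. If $[d,\mathfrak s]\ne0$, then all of $\mathfrak s$ kills $J_{22}$, and hence also $J_{11}=\theta J_{22}$. But then $\mathfrak s$ commutes with $d$. So $[d,\mathfrak s]=0$, and $d$ kills $A$.

It follows that $d$ commutes with $\theta$ and kills $J_{11}$. From $0=dm=m(m'm)$ we get $M_{11}M_{11}=0$. Hence $dx=2m(m'x)$ for $x\in M_{12}$. For $w\in V'$ we have $w(dx)=d(wx)=0$, and so

$$V'\big(M_{11}(M_{11}M_{12})\big)=0.$$

The subspace $M_{11}M_{12}\subseteq V'$ is stable under $\mathfrak s$, so it is $0$ or $V'$. In the second case, (1.7) gives $mw^2=0$ for all $w\in V'$, so $M_{11}=0$. In both cases $M_{11}M=0$, and likewise $M_{22}M=0$.

As $v$ varies, we obtain $(VM)M=0$. So $VM$ is an ideal, and it must be zero. Then $A$ acts on $M$ by scalars, contrary to the choice of $U$. $\square$

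## §5. Superalgebras with a point

We begin with a result of Posner [P], in the form that we need.

**Lemma 5.1.** *Let $N$ be a unital supercommutative algebra and $\mathfrak D$ a set of homogeneous derivations. A minimal nonzero $\mathfrak D$-stable ideal $P$ with $P^2\ne0$ is generated by an idempotent.*

*Proof.* Take a homogeneous $p\in P$, $p\neq0$. Since $P=P^2$, we can write $p=\sum c_i(h_ip)(h_i'p)$. Here $h_i,h_i'$ are words of total length at most $k$ in a finite set $\mathfrak D'\subseteq\mathfrak D$. Let $P_l$ be the ideal generated by the images of $p$ under words of length at most $l$ in $\mathfrak D'$. Then $P_l\subseteq\sum_{i+j\le l+k}P_iP_j$, so $P_l=P_{l-1}$ for $l>k$.

Thus $P_k$ is finitely generated and equal to its square. By Nakayama's lemma it is generated by an idempotent. It is then stable under all derivations, so $P_k=P$. $\square$

**Proposition 5.2.** *Let $N\ne\mathbb F1$ be a subalgebra of $J^\sharp$ containing $1$. Suppose that $k(k'u)=(kk')u$ and $D_{u,k}J^\sharp\subseteq N$ for all $k,k'\in N$ and $u\in J^\sharp$. Then $J$ is a twisted Kantor double.*

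*Proof.* Each $\lambda=D_{u,k}$ is a derivation that kills $N$. So it is $N$-linear, and

$$\lambda(v)w+\lambda(w)v=\lambda(vw)\in N.\tag{5.3}$$

The images of these maps span an ideal $P\subseteq J$ of $N$. It is nonzero, since otherwise $N$ would act through the centroid.

Let $\mathfrak D$ consist of the derivations $k\mapsto D_{u,k}w$ of $N$, and let $P'\subseteq P$ be a nonzero $\mathfrak D$-stable ideal. Since $u(pw)=p(uw)+D_{u,p}w$, the space $P'J^\sharp$ is an ideal, so it equals $J$. Applying the maps $\lambda$ gives $P\subseteq P'P$. By Lemma 5.1, $P$ is generated by an idempotent, which is then an identity for $J=PJ^\sharp$. So $J=J^\sharp$ and $P=N$.

Write $1=\sum\lambda_i(w_i)$. By (5.3), $v\equiv-\sum\lambda_i(v)w_i$ modulo $N$, so $J/N$ is finitely generated and projective. At each prime of $N$, some $\lambda(w)$ is invertible with $w$ homogeneous. By (5.3), $w$ is a local basis of $J/N$. It is odd, because for even $w$ we would have $2\lambda(w)w\in N$.

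Thus $J=N\oplus\mathcal L$ with $\mathcal L$ projective of rank $(0|1)$. The product induces an $N$-bilinear map $\mathcal L\times\mathcal L\to J/N$. It vanishes locally, since $w^2=0$. $\square$

For the rest of this section and in §6, $\mathbb F$ is algebraically closed and $(\tau,\varphi)$ is a point over $\mathbb F$. Extend these maps to $J^\sharp$ by $\tau(1)=1$, $\tau(M)=0$ and $\varphi(A^\sharp)=0$. Then $\varphi(uv)=\tau(u)\varphi(v)+\tau(v)\varphi(u)$.

Let $O=\mathcal U(\mathfrak d)^*$ be the coinduced algebra. It is supercommutative, and $\mathfrak d$ acts on it by derivations. Let $O^n$ consist of the functions vanishing on the part of $\mathcal U(\mathfrak d)$ of degree less than $n$. This is a complete algebra filtration, and $\mathfrak dO^n\subseteq O^{n-1}$.

By Frobenius reciprocity, there are unique $\mathfrak d$-equivariant maps $u\mapsto\gamma_u$ and $u\mapsto\delta_u$ from $J^\sharp$ to $O$ whose values at $1\in\mathcal U(\mathfrak d)$ are $\tau$ and $\varphi$. In the Grassmann envelope, $\gamma_u$ is even and $\delta_u$ is odd. By uniqueness,

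$$\delta_{uv}=\gamma_u\delta_v+\gamma_v\delta_u.$$

Put $q(u,v)=\gamma_{uv}-\gamma_u\gamma_v$. Expanding $\delta(D_{u,v}w)$ gives

$$D_{u,v}\delta_w=q(v,w)\delta_u-q(u,w)\delta_v.\tag{5.4}$$

Fix $x\in M$ with $\varphi(x)=1$, so that $\delta_x$ is invertible. Taking $u=v=x$ in (5.4) gives $2q(x,w)\delta_x=\pm D_{x,x}\delta_w$. Taking only $u=x$ then gives

$$q(v,w)=Y_v\delta_w,\qquad Y_v=\pm\delta_x^{-1}D_{x,v}\pm\tfrac12\delta_x^{-2}\delta_vD_{x,x}.\tag{5.5}$$

Here $Y_v$ is an odd derivation with $Y_vO^n\subseteq O^{n-1}$. Consequently,

$$\gamma_{uv}=\gamma_u\gamma_v+Y_u\delta_v,\qquad \delta(D_{u,v}w)=-Y_w(\delta_u\delta_v).\tag{5.6}$$

These formulas show that $\ker\gamma\cap\ker\delta$ is an ideal. It does not contain $J$, so it is zero.

Let $N=\ker\delta$. For $k\in N$ we have $\gamma_{ku}=\gamma_k\gamma_u$, $\delta_{ku}=\gamma_k\delta_u$ and $\delta(D_{u,k}w)=0$. So Proposition 5.2 applies unless $N=\mathbb F1$.

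**Proposition 5.7.** *Either $J$ is a twisted Kantor double, or $\ker\delta=\mathbb F1$. In the latter case $J^\sharp$ satisfies the identity*

$$D_{a,y^2}=0,\qquad\text{where } y=D_{a,w}a.\tag{5.8}$$

*Proof.* Assume that $N=\mathbb F1$. By (5.4) and (5.6), we have modulo $\delta_a$

$$\delta_y\equiv-q(a,a)\delta_w,\qquad \gamma_y\equiv(Y_a\gamma_a)\delta_w.$$

Since $\delta_a^2=\delta_w^2=0$, it follows that $\delta_a\delta_{y^2}=2\delta_a\gamma_y\delta_y=0$. By (5.6), $D_{a,y^2}$ takes its values in the scalars. A nonzero derivation $J^\sharp\to\mathbb F1$ would give $\dim J^\sharp/\mathbb F1\le1$, by (5.3). This is impossible for a simple $J$ with $M\ne0$. $\square$

## §6. The case $\ker\delta=\mathbb F1$

The subspace $B=\ker\varphi$ is a subalgebra of $J^\sharp$, and it acts on $J^\sharp/B$ through $\tau$. Put $\langle u,v\rangle=\tau(uv)-\tau(u)\tau(v)$. By (1.5),

$$\langle u,vw\rangle=\tau(v)\langle u,w\rangle+\tau(w)\langle u,v\rangle\qquad(u,v,w\in B).$$

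Let $V$ be the quotient of $B$ by the radical of this form. Then $b\mapsto\tau(b)+\bar b$ is an epimorphism from $B$ onto the superform algebra $\mathbb F1\oplus V$. Call its kernel $R$.

Suppose that $V_{\bar0}=0$. Then $\varphi(D_{a,m}b)=-\langle a,b\rangle\varphi(m)=0$ for $a,b\in A^\sharp$ and $m\in M$. So $\varphi\circ\mathfrak d_{\bar1}=0$. Since $\mathcal U(\mathfrak d)=\mathcal U(\mathfrak d_{\bar0})+\mathfrak d_{\bar1}\mathcal U(\mathfrak d)$, we get $A^\sharp\subseteq\ker\delta$. Hence $A=\mathbb F1$, and $J$ is the superalgebra of a superform. From now on we assume that $V_{\bar0}\ne0$.

Define

$$B^{(n)}=\{u\mid\gamma_u\in O^n,\ \delta_u\in O^{n+1}\}.$$

By (5.6), these are ideals of $B=B^{(0)}$, with $J^\sharp B^{(n)}\subseteq B^{(n-1)}$ and $B^{(1)}\subseteq R$. Their intersection is zero. So the completion $E$ of $J^\sharp$ is a Jordan superalgebra, and it satisfies (5.8). We keep the names $B$ and $R$ for the closures. The pair $(\gamma,\delta)$ remains injective on $E$. Since ideals are stable under $\mathfrak d$, no nonzero ideal of $E$ lies in $\ker\tau\cap\ker\varphi$.

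We next construct an idempotent in $E$. Choose $a\in A^\sharp$ with $\tau(a)=0$ and $\tau(a^2)=1$, and put $b=a^2-1\in R$. Induction with (5.6) gives $\delta(b^n)=f_n\delta_b$ and $\gamma(b^n)\equiv g_n$ modulo $\delta_b$, where $f_1=1$, $g_1=\gamma_b$ and

$$f_{n+1}=\gamma_bf_n+g_n,\qquad g_{n+1}=\gamma_bg_n+q(b,b)f_n.$$

Both $\gamma_b$ and $q(b,b)$ lie in $O^1$, so $\delta(b^n)\to0$. By (5.6), also $\gamma(b^n)\to0$. Thus $v=a(1+b)^{-1/2}$ exists in $E$, with $v^2=1$ and $\tau(v)=0$. Let $e=\frac12(1+v)$, and let $V'$ be the orthogonal complement of $\bar v$ in $V$.

**Lemma 6.1.** *For any even idempotent $e$ of $E$, any odd $x\in E_{12}$, and any $k\in E_{11}$ and $k'\in(E_{12}^2)_{11}$, we have $\big((kx)(k'x)\big)_{22}=0$.*

*Proof.* In (5.8), take $a=e+\lambda k$ with $\lambda\in\mathbb F$, and $w\in E_{12}$. Then $y=-L_a^2w$, and the coefficient of $\lambda$ gives $D_{k,(w^2)_{11}}=0$. So $L_k$ commutes with $L_{k'}$. By (1.7), the element

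$$\big((kx)(k'x)\big)_{22}=\big(x(k(k'x))\big)_{22}$$

is symmetric in $k,k'$. As $x$ is odd, it is also antisymmetric. $\square$

**Proposition 6.2.** *If $\dim V'\ge3$, then $J$ is the superalgebra of a superform.*

*Proof.* Use Peirce spaces relative to $e=\frac12(1+v)$. Since $v$ acts as zero on $E/B$, we have $E_{11}+E_{22}\subseteq B$, and we may take $x\in E_{12}$ odd with $\varphi(x)=1$. Write

$$E_{11}=\mathbb Fe\oplus R_1,\qquad E_{22}=\mathbb F(1-e)\oplus R_2,\qquad E_{12}=\mathbb Fx\oplus B_{12},$$

where $R_i=R\cap E_{ii}$ and $B_{12}=B\cap E_{12}$. The image of $B_{12}$ in $V$ is $V'$, and $yy'\equiv\langle y,y'\rangle1$ modulo $R$ for $y,y'\in B_{12}$.

Let $\Lambda\subseteq V'$ be the image of $R_1x\subseteq B_{12}$. Choose $y,y'\in B_{12}$ with $\langle y,y'\rangle=1$. For $k'\in R_1$, the element $k''=k'(yy')_{11}$ lies in $(E_{12}^2)_{11}$ by (1.7), and $k''x\equiv k'x$ modulo $R$. So Lemma 6.1 shows that $\Lambda$ is totally isotropic.

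For $y,y'\in B_{12}$, the derivation $D_{y,y'}$ preserves $R_1$ and maps $x$ into $B_{12}$. Hence $\Lambda$ is stable under the operators $z\mapsto\langle y',z\rangle y-\langle y,z\rangle y'$. If $\Lambda$ contained a homogeneous $z\ne0$, it would contain $z^\perp$. This is impossible when $\dim V'\ge3$. So $R_1E_{12}\subseteq R$, and likewise $R_2E_{12}\subseteq R$.

We claim that $(ky')y\in R$ for $k\in R_1$ and $y,y'\in E_{12}$. This is clear if $y\in B_{12}$, and it follows from (1.7) if $y'\in B_{12}$. Consequently $D_{x,y}$ preserves $R_1$ for $y\in B_{12}$. Now take $y,y'\in B_{12}$ with $\langle y,y'\rangle\ne0$, and put $d=D_{x,y}$. Then

$$[d,D_{x,y'}]=D_{dx,y'}\pm D_{x,dy'},\qquad \varphi(dy')=\langle y,y'\rangle\neq0.$$

So $D_{x,x}$ preserves $R_1$ too. This settles the remaining case $y=y'=x$ of the claim, and the same argument applies to $R_2$.

It follows that $R_1+R_2+R_1E_{12}+R_2E_{12}$ is an ideal of $E$ inside $R$. So it is zero. Thus for $y,y'\in E_{12}$ we have $yy'\in\omega(y,y')v+\mathbb F1$, where the form $\omega$ vanishes on $B_{12}\times B_{12}$.

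Given a homogeneous $y\in B_{12}$, choose $y',z\in B_{12}$ with $\langle y,z\rangle=0$ and $\langle y',z\rangle=1$. Then $D_{y,y'}z=y$. Since $\omega$ is invariant under $D_{y,y'}$,

$$\omega(y,x)=\pm\omega(z,D_{y,y'}x)=0.$$

So $\omega=0$, and $J^\sharp$ is the superalgebra of a supersymmetric form. The radical of the form is an ideal with zero square, so it is zero. Hence $J^\sharp$ is simple and equals $J$. $\square$

For the remaining case we use the theorem of Cantarini and Kac [CK]: an infinite-dimensional linearly compact simple Jordan superalgebra is $JCK$, $JS$, or $JP(m,n)$ with $m\ge1$. The last is a Kantor double $\Gamma\oplus\Gamma x$, where $\Gamma$ is the algebra of power series in $m$ even and $n$ odd variables. For even $m$, the bracket is the standard nondegenerate Poisson bracket. For odd $m$, there is a distinguished even variable $t$, and the bracket is

$$\{f,g\}=(1-\mathcal E)f\cdot\partial_tg-\partial_tf\cdot(1-\mathcal E)g+\{f,g\}_0.$$

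Here $\mathcal E$ and $\{\,,\}_0$ are the Euler operator and the Poisson bracket in the other variables.

**Proposition 6.3.** *Suppose that $\dim V'\le2$ and that $J$ is infinite-dimensional. Then $J$ is a twisted Kantor double, or a twisted form of $JS$, or a dense subalgebra of $JCK$ to which $\tau$ and $\varphi$ extend continuously.*

*Proof.* We first show that $E$ is linearly compact. The stabilizer of $B$ in $\mathfrak d$ contains $D_{B,B}$ and $D_{x,R}$ (with $B$ and $R$ taken in $J^\sharp$), so it has finite codimension. For $d$ in this stabilizer, $\varphi\circ d$ and $\tau\circ d$ vanish on $B$, so they are multiples of $\varphi$. For $\tau\circ d$, this follows by applying $\varphi\circ d$ to $bx$. By the Poincaré–Birkhoff–Witt theorem, each $B^{(n)}$ has finite codimension.

Let $\hat J$ be the closure of $J$, and let $\mathcal I$ be a nonzero closed ideal of $\hat J$. It is not contained in $\ker\varphi$, since $\tau(u)=\pm\varphi(ux)$ for $u\in B$. So $\hat J/\mathcal I$ is a quotient of $B\cap\hat J$, which is an inverse limit of finite-dimensional algebras. If $\mathcal I\ne\hat J$, then $J$ has a nonzero finite-dimensional quotient, which is impossible. Hence $\hat J$ is simple.

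If $\hat J$ has an identity $\epsilon$, then $\mathbb F(1-\epsilon)$ is an ideal in $\ker\tau\cap\ker\varphi$. In that case $E=\hat J$.

*Suppose that $\hat J=JP(m,n)$.* By Proposition 5.2, it suffices to find a nonscalar element of $J^\sharp\cap\Gamma$. If $n=0$, then $A\subseteq\Gamma$.

Let $n\ge1$, and choose an odd coordinate $\xi$ such that $v=\xi x$ has square $1$. If $(m,n)\ne(1,1)$, there are linear coordinates $g,h$, other than $t$ and possibly equal, with $\{\xi,g\}=\{\xi,h\}=0$ and $\{g,h\}\ne0$. Relative to $\frac12(1+v)$, the elements $x,gx,hx$ lie in $E_{12}$, while $k=g(1+v)$ and $k'=h(1+v)$ lie in $E_{11}$. The product $(kx)(k'x)=(gx)(hx)$ is a nonzero scalar. So $(E_{12}^2)_{11}=E_{11}$, and Lemma 6.1 is contradicted.

If $(m,n)=(1,1)$, the even part of $\hat J$ is the associative algebra $\mathbb F[[t]][v]$. For odd elements $u,u_1$ with $x$-coefficients $g,g_1$, the derivation $D_{u,u_1}$ acts on it as $2gg_1\partial_t$. Take $a\in A$ and $u\in M$, and write $b=D_{u,u}a=f_0+f_1v$. The $x$-coefficient of $bu$ is $f_0g$. Hence

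$$2D_{bu,u}a-b^2=2f_0b-b^2=f_0^2-f_1^2\in J\cap\Gamma.$$

This element is not a scalar when $a$ is close to $t^2$ and $u$ is close to $x$.

*Suppose that $\hat J=JS$.* For $u=gy$, $u_1=g_1y$ and even $p$, we have

$$D_{u,u_1}p=gg_1p',\qquad 2(pu)u_1=p(uu_1)-D_{u,u_1}p.$$

So $P+PM$ is an ideal of $J$ for every $\mathfrak d_{\bar0}$-stable ideal $P$ of $A$. By Lemma 5.1, applied in $\mathbb F+A\subseteq\mathbb F[[t]]$, the algebra $A$ is unital and $\mathfrak d_{\bar0}$-simple.

The maps $\lambda:u\mapsto D_{u,u_1}p$ are linear for the natural $A$-module structure on $M\subseteq\mathbb F[[t]]y$, and they satisfy $\lambda(u)u_2=\lambda(u_2)u$. Their images span a nonzero stable ideal, which must be $A$. So $M$ is projective of rank one. By density, $J\otimes_A\mathbb F[[t]]\to JS$ is onto, and it is bijective by comparison of ranks. $\square$

**Proposition 6.4.** *Suppose that $\mathbb F$ is uncountable with $|\mathbb F|>\dim J$, that $J$ is dense in $JCK$, and that no scalar extension of $J$ is a twisted Kantor double. Then $J$ is a twisted form of $JCK$.*

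*Proof.* Put $\Gamma=\mathbb F[[t]]$. The center of $A$ is $Z=J\cap\Gamma$. It contains all products of two associators of $A$, so it is dense in $\Gamma$. For $p\in Z$, $u=[g,\mathbf b]$ and $u_1=[g_1,\mathbf b_1]$, formula (1.2) gives

$$D_{u,u_1}p=-2gg_1p',\qquad (pu)u_1=p(uu_1)-\tfrac12D_{u,u_1}p.\tag{6.5}$$

There are enough $\Gamma$-linear functionals on $JCK$ mapping $J$ into $Z$ to separate points. On the even part, take $\lambda(a)=(D_{a,b}c)c_1$ and $a\mapsto\lambda(ac_2)$, where $b,c\in A$ and $c_1,c_2$ are associators of $A$. On the odd part, take $u\mapsto D_{u,u_1}p$ and $u\mapsto\lambda(uu_1)$. By Cramer's rule, $J$ has rank $8$ over $Z$, and for some nonzero $z\in Z$ we have

$$z\cdot\mathrm{id}_J=\sum\lambda_i(\,\cdot\,)w_i,\qquad \lambda_i\in\mathrm{Hom}_Z(J,Z),\quad w_i\in J.\tag{6.6}$$

Let $P$ be a nonzero $\mathfrak d_{\bar0}$-stable ideal of $Z$. We claim that $PM=M$. If not, apply Proposition 3.5 to the stable submodule $PM$. Case (a) is excluded by Proposition 4.3, since $A$ is PI and $Z$ is infinite-dimensional. So there is a point with $\tau(P)=0$ over some algebraically closed field $\mathbb K$.

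The even part of $J\otimes\mathbb K$ is nonassociative and has infinite-dimensional center. The results of §§5, 6, applied to the new point, therefore make $J\otimes\mathbb K$ dense in $JCK$ over $\mathbb K$, with $\tau$ continuous. By (6.5) and density, $P\otimes\mathbb K$ contains a unit of $\mathbb K[[t]]$, so it is dense in $\mathbb K[[t]]$. This contradicts $\tau(1)=1$, and the claim follows.

Apply the claim to $P^2$. By (6.5), $MM\subseteq P^2A+P^2\subseteq PA$, so $J=PJ$. The ideal $P_0$ spanned by the images of all $Z$-linear maps $J\to Z$ is nonzero and stable. Since $J=PJ$, it lies in every such $P$. By Lemma 5.1, $P_0$ contains a nonzero idempotent, which must be $1$. So $Z$ is unital and $\mathfrak d_{\bar0}$-simple.

The elements $z$ satisfying (6.6) form a nonzero stable ideal, so $1$ is among them. Thus $J$ is finitely generated and projective. The map $J\otimes_Z\Gamma\to JCK$ is onto by density, and it is bijective by comparison of ranks. $\square$

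## §7. The structure of the simple Jordan superalgebras

We can now assemble the preceding results.

**Theorem 7.1.** *Let $J=A\oplus M$ be a simple Jordan superalgebra of characteristic zero, with centroid $\mathbb F$.*

(a) *If $A$ is not PI, then $J$ is hermitian.*

(b) *If $A$ is PI, then for some algebraically closed field $\mathbb K\supseteq\mathbb F$, the superalgebra $J\otimes\mathbb K$ is one of the following:*

- *a finite-dimensional simple Jordan superalgebra;*
- *the superalgebra of a superform;*
- *a twisted Kantor double;*
- *a twisted form of $JCK$;*
- *a twisted form of $JS$.*

*Proof.* Part (a) is Theorem 2.2. In (b), the case $M=0$ is Zelmanov's theorem, quoted in §4. Let $M\ne0$. Extend $\mathbb F$ to an uncountable algebraically closed field with $|\mathbb F|>\dim J$, and apply Proposition 3.5 with $M_0=0$.

In case (a) of that proposition, $J$ is finite-dimensional by Proposition 4.6. In case (b), extend scalars again so that the point is defined over the ground field. By Proposition 5.7, either $J$ is a twisted Kantor double or $\ker\delta=\mathbb F1$. The latter case is settled by the discussion of $V_{\bar0}=0$ in §6, together with Propositions 6.2, 6.3 and 6.4. $\square$

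In the finite-dimensional list [K], [Ka], the only nonunital member is the three-dimensional Kaplansky superalgebra $K_3$, whose even part is a field. Having an identity element is unaffected by scalar extension. So we obtain the following.

**Corollary 7.2.** *A simple Jordan superalgebra of characteristic zero whose even part has no identity element is hermitian. A simple nonunital Jordan superalgebra that is not hermitian becomes $K_3$ or a twisted form of $JS$ after an extension of scalars.*

Finally, we return to the Lie superalgebras (1.1).

**Corollary 7.3.** *Let $L$ be a simple Lie superalgebra of characteristic zero on which $\mathfrak{sl}_2$ acts nontrivially by derivations, as a sum of adjoint and trivial modules. Then*

$$L\cong(\mathfrak{sl}_2\otimes J)\oplus D_{J,J}$$

*for one of the simple Jordan superalgebras $J$ described in Theorem 7.1. In particular, the simple $\mathrm A_1$-graded Lie superalgebras are those obtained from the simple unital $J$ in that theorem.*

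*Proof.* Write $L$ as in (1.1). By simplicity, $D=\langle J\mid J\rangle$, and $D$ acts faithfully on $J$. Also $J^2\ne0$, since $L$ is perfect. An ideal $I$ of $J$ gives the ideal $(\mathfrak{sl}_2\otimes I)\oplus D_{I,J}$ of $L$. So $J$ is simple. The action of $\mathfrak{sl}_2$ is inner exactly when $J$ is unital. $\square$

**Remark 7.4.** Theorem 7.1(b) describes $J$ only after an extension of scalars, and we have not determined the forms over a given field. The proof uses characteristic zero at several places, notably in Proposition 3.5 and in the appeal to [CK]. It does not address the conjecture in positive characteristic.
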